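\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Harnack inequality on Sierpi\'nski carpets]{Harnack inequality for $p$-harmonic functions on generalized Sierpi\'nski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Coupling, Harnack inequality, Menger sponge, $p$-energy, Poincar\'e inequality, Sierpi\'nski carpet.}
\subjclass[2020]{28A80, 31C20, 31C45, 31E05, 46E36}

\begin{abstract}
We prove the Harnack inequality for $p$-harmonic functions on the graphs of all generalized Sierpi\'nski carpets, in every dimension and for every $1<p<\infty$. The main step is a Poincar\'e inequality with sharp scaling, which comes from a coupling that steers two tokens along mirror images of one path.
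\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and statement of the main results}
Sierpi\'nski carpets became a testing ground for analysis on fractals through the work of Barlow and Bass. They proved the Harnack inequality for harmonic functions, first in the plane \cite{BB89}, where paths are forced to cross, and later in every dimension \cite{BB99a,BB99b} by coupling two diffusions. Kusuoka and Zhou \cite{KZ} proposed an analytic approach based on comparing a Poincar\'e constant with an effective resistance, and they verified the comparison for carpets of low dimension. Their approach has been carried over to $p$-energies with $p\neq2$ in \cite{Ki,Sh,MS}, together with a restriction on the dimension. In this paper we remove that restriction.

We regard subsets of $\Z^d$ as graphs, and write $x\sim y$ for nearest neighbors. A \emph{small box} is a product of $d$ sets, each consisting of one integer or of two consecutive integers. Fix $d\ge2$, $\ell\ge3$ and a pattern $D\subset\{0,\dots,\ell-1\}^d$ such that
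\begin{itemize}
\item[(C1)] $D$ is invariant under the isometries of the cube $\{0,\dots,\ell-1\}^d$;
\item[(C2)] $D$ is connected and contains $0$;
\item[(C3)] the intersection of $D$ with any small box is empty or connected.
\end{itemize}
Every generalized Sierpi\'nski carpet in the sense of \cite{BBKT} has these properties. The graph of the carpet is
\[
V:=\bigcup_{k\ge0}V_k,\qquad V_0:=\{0\},\qquad V_{k+1}:=\ell^kD+V_k .
\]
We put $N:=\#D$ and $d_f:=\log N/\log\ell$. We write $|x|$ for the maximum norm and $B(x,r):=\{y\in V:|y-x|\le r\}$.

Given weights $w_{xy}=w_{yx}\in[\Lambda^{-1},\Lambda]$ on the edges, a function $u:V\to\R$ is \emph{$p$-harmonic} in a set if
\[
\Delta_pu(x):=\sum_{y\in V,\ y\sim x}w_{xy}\,|u(y)-u(x)|^{p-2}\big(u(y)-u(x)\big)=0
\]
at each point $x$ of the set. Our main result is the following.

\begin{theorem}\label{thm:harnack}
Let $1<p<\infty$. There are $C\ge1$ and $\alpha\in(0,1)$, depending only on $d$, $\ell$, $p$ and $\Lambda$, such that the following holds for all $x_0\in V$ and $R\ge1$. If $u$ is nonnegative and $p$-harmonic in $B(x_0,36\ell R)$, then
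\[
\max_{B(x_0,R)}u\le C\min_{B(x_0,R)}u .
\]
If $u$ is $p$-harmonic in $B(x_0,2R)$, then
\[
|u(x)-u(z)|\le C\Big(\frac{|x-z|}{R}\Big)^{\alpha}\osc_{B(x_0,2R)}u\qquad\text{for }x,z\in B(x_0,R).
\]
\end{theorem}

The theorem rests on a Poincar\'e inequality and a capacity bound with the same exponent. Let $(f)_U$ be the average of $f$ over a finite set $U$, and let
\[
E(f;U):=\sum_{\{x,y\}\subset U,\ x\sim y}|f(x)-f(y)|^p .
\]
If $f$ takes values in a Banach space, $|\cdot|$ denotes its norm.

\begin{theorem}\label{thm:poincare}
Let $1\le p<\infty$. There are $\beta=\beta(D,p)\ge p$ and $C=C(d,\ell,p)$ such that the following holds for all $x\in V$ and $r\ge1$.
\begin{itemize}
\item[(a)] Every map $f$ from $V$ to a Banach space satisfies
\[
\sum_{B(x,r)}\big|f-(f)_{B(x,r)}\big|^p\le Cr^{\beta}E\big(f;B(x,4\ell r)\big).
\]
\item[(b)] There is $\eta:V\to[0,1]$ with $\eta=1$ on $B(x,r)$, $\eta=0$ outside $B(x,2r)$, and $E(\eta;V)\le Cr^{d_f-\beta}$.
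\end{itemize}
\end{theorem}

As a consequence, the Sobolev space on the compact carpet is reflexive for every $p>1$, and the H\"older continuous functions in it are dense. See Theorem \ref{thm:limit}.

For $p=2$ and real valued functions, these results follow from the work of Barlow and Bass. Kigami \cite{Ki} and Shimizu \cite{Sh} treated exponents $p$ above the Ahlfors regular conformal dimension. There $\beta>d_f$, and functions of finite energy are automatically continuous. The closest result is due to Murugan and Shimizu \cite{MS}, who proved Poincar\'e and Harnack inequalities under the condition $d_f-\beta<1$. This covers the planar carpet for all $p>1$, and they leave the higher dimensional case open. Eriksson-Bique \cite{EB} has since shown that volume doubling, a Poincar\'e inequality and a matching capacity bound imply the cutoff Sobolev inequality. Thus the missing ingredient is Theorem \ref{thm:poincare}(a). We know of no earlier proof of it when $d_f-\beta\ge1$ and $p\ne2$.

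This range contains basic examples. If $D$ contains $n$ full lines parallel to the first axis, then \eqref{eq:cap} and \eqref{eq:scaling} below give $d_f-\beta\ge\log_\ell n+1-p$. Hence $d_f-\beta\ge1$ for the Menger sponge when $p\le\log_34$. The same holds for $\{0,1,2\}^d$ with its center removed when $p\le\log_3(3^{d-1}-1)$. We make no claim about the optimal value of $\alpha$.

\subsection{Heuristic idea of the coupling and the method of the proof}
We take our terminology, and the suggestion that couplings can handle nonlinear problems, from the method that Arroyo, Luiro, Parviainen and Ruosteenoja \cite{ALPR}, following \cite{LP}, used for tug-of-war games. They turn a regularity question for $f$ into a bound on the size of
\[
G(x,z):=f(x)-f(z),
\]
which vanishes on the diagonal. A player steers two tokens towards the diagonal, answering an opponent with a strategy that depends on how far apart the tokens are. An explicit comparison function dominates the cost of this strategy, and hence it dominates $G$.

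On a carpet, the natural measure of separation comes from the folding maps of Barlow and Bass. Fold $V_k$ onto its corner $V_j$, and say that two points agree at level $j$ if they have the same image. All pairs agree at level $0$, and agreement at level $k$ means equality. Barlow and Bass let a diffusion raise the level. To show that it makes the required moves, they split the exit probability among finitely many symmetric pieces of a boundary. This step has no evident nonlinear analogue, because $p$-harmonic measure is not subadditive \cite{LMW}.

We therefore let a player do the steering, in a way that resembles \cite{ALPR}. The opponent chooses a path $\gamma$ that crosses $V_k$. One token starts on $\gamma$ and the other at a uniformly distributed point. The player may only use mirror images of $\gamma$, and pays $|\nabla f|$ along the way. The mirror images of a path crossing a cube form a connected network, a fact used by Bourdon and Kleiner \cite{BK}. Along this network the level of agreement can be raised by one.

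If the player uses all of $\gamma$ in each of the $k$ rounds, the bound loses a factor $k$. In round $j$ we use only the piece of $\gamma$ that crosses one slab of width $\ell^j$, and we average over the starting point on $\gamma$. Round $j$ then has weight $\ell^{j-k}$, and these weights are summable. The expected total cost is at most the length of $\gamma$ with respect to a function $\rho$ that does not depend on $\gamma$ and satisfies $\|\rho\|_p\le C\|\nabla f\|_p$. This is our comparison function. The duality between paths and capacity then yields the Poincar\'e inequality. No equation is used in this part, which is why it works for all $p$ and all target spaces.

\subsection{Outline of the paper}
Section \ref{sec:prelim} contains the notation, the comparison function and the statement of the key Lemma \ref{lem:key}, which is proved in Section \ref{sec:key}. We deduce Theorem \ref{thm:poincare} in Section \ref{sec:poincare} and Theorem \ref{thm:harnack} in Section \ref{sec:harnack}. Section \ref{sec:limit} treats the compact carpet, and the appendix collects the geometric facts. The last three sections adapt known techniques, which are credited where they appear. The proofs are complete and rely only on textbook results.

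\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on $d$, $\ell$, $p$ and, in Section \ref{sec:harnack}, on $\Lambda$. We write $A\asymp B$ if $A\lesssim B\lesssim A$.

Since $V=\ell^jV+V_j$, the graph $V$ is partitioned into the \emph{$j$-cells}
\[
Q_j(a):=\ell^ja+V_j,\qquad a\in V,
\]
each with $N^j=\ell^{jd_f}$ points. Two $j$-cells $Q_j(a)$ and $Q_j(b)$ are \emph{adjacent} if $a\sim b$. The \emph{faces} of $V_j$ are its subsets $\{y_m=0\}$ and $\{y_m=\ell^j-1\}$. Let $\Gamma$ be the symmetry group of the $d$-dimensional cube. By (C1) it acts on each $V_j$. We denote by $R_m$ the reflection $y_m\mapsto\ell^j-1-y_m$, and by $T_m$ the exchange of $y_1$ and $y_m$.

The \emph{folding map} $\varphi_j:V\to V_j$ is defined by
\[
\varphi_j(\ell^ja+y):=R_1^{a_1}\cdots R_d^{a_d}\,y,\qquad a\in V,\ y\in V_j .
\]
It is a graph isomorphism on each $j$-cell. It sends both ends of an edge between different $j$-cells to the same point, so it maps connected sets to connected sets. Moreover,
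\begin{equation}\label{eq:fold}
\varphi_j\circ\varphi_{j+1}=\varphi_j .
\end{equation}
Indeed, $\varphi_j$ is the quotient map of the group generated by the reflections in the hyperplanes $x_m\in\ell^j\Z-\frac12$, and this group contains the corresponding group for $j+1$.

By Lemma \ref{lem:connected}, cells are connected and $V$ satisfies (C3). Hence, if $r\ge1$ and $\ell^{j-1}\le2r<\ell^j$, there is a small box $\Pi$ such that
\begin{equation}\label{eq:ball}
B(x,r)\subset\bigcup_{a\in V\cap\Pi}Q_j(a)\subset B(x,4\ell r),\qquad V\cap\Pi\ \text{is connected}.
\end{equation}
The ball also contains the $i$-cell of $x$ whenever $\ell^i\le r$. Thus $\#B(x,r)\asymp r^{d_f}$ for $r\ge1$.

For $k\ge1$, a \emph{crossing} of $V_k$ is a simple path in $V_k$ from the face $\{x_1=0\}$ to the face $\{x_1=\ell^k-1\}$. The conductance between these faces is
\begin{equation}\label{eq:cap}
\cC_k:=\min\big\{E(f;V_k): f=0\text{ on }\{x_1=0\},\ f=1\text{ on }\{x_1=\ell^k-1\}\big\}>0 .
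\end{equation}
We set $\cC_0:=1$.

\subsection{Comparison function}\label{sec:comp}
Fix $k\ge1$ and a map $f$ from $V_k$ to a Banach space. Put $G(x,z):=f(x)-f(z)$ and
\[
g(x):=|\nabla f|(x):=\sum_{y\in V_k,\ y\sim x}|f(x)-f(y)| .
\]
Then $\|g\|_p^p\lesssim E(f;V_k)$, where $\|\cdot\|_p$ is the norm of $\ell^p(V_k)$. Also,
\begin{equation}\label{eq:cost}
|G(x,z)|\le\sum_{y\in S}g(y)\qquad\text{if $S\subset V_k$ is connected and }x,z\in S .
\end{equation}
For $0\le j<k$ we average $g$ over all mirror images at level $j$:
\[
g_j(x):=\frac1{N^{k-j}\,\#\Gamma}\sum_{\tau\in\Gamma}\ \sum_{\substack{z\in V_k\\ \varphi_j(z)=\tau\varphi_j(x)}}g(z).
\]
Each fiber of $\varphi_j$ in $V_k$ has $N^{k-j}$ points. Jensen's inequality and an exchange of the sums therefore give $\|g_j\|_p\le\|g\|_p$. Our comparison function is
\[
\rho:=g+N\,\#\Gamma\sum_{j=0}^{k-1}\ell^{j-k}g_j ,
\]
and it satisfies
\begin{equation}\label{eq:rho}
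\|\rho\|_p^p\lesssim E(f;V_k).
\end{equation}

\subsection{Statement of the key lemma for the comparison function}
We first record the standard link between crossings and conductance.

\begin{lemma}\label{lem:dual}
Let $k\ge1$, $\lambda\ge0$ and $\sigma:V_k\to[0,\infty)$. If $\sum_{y\in\gamma}\sigma(y)\ge\lambda$ for every crossing $\gamma$, then $\lambda^p\cC_k\lesssim\|\sigma\|_p^p$.
\end{lemma}

\begin{proof}
We may assume $\lambda=1$. Give each edge $xy$ the length $\sigma(x)+\sigma(y)$, and let $h$ be the resulting distance from the face $\{x_1=0\}$. Then $h\ge1$ on the opposite face, so $\min\{h,1\}$ is admissible in \eqref{eq:cap}. Its increment along $xy$ is at most $\sigma(x)+\sigma(y)$.
\end{proof}

The following lemma is the heart of the paper.

\begin{lemma}\label{lem:key}
Let $f$ and $\rho$ be as in Section \ref{sec:comp}. For every crossing $\gamma$ of $V_k$ and every $x\in\gamma$,
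\[
\big|f(x)-(f)_{V_k}\big|\le\sum_{y\in\gamma}\rho(y).
\]
\end{lemma}

\section{Proof of the key Lemma \ref{lem:key}}\label{sec:key}

For $0\le j\le k$ and $x\in V_k$, let
\[
A_jf(x):=\frac1{N^{k-j}}\sum_{\substack{z\in V_k\\ \varphi_j(z)=\varphi_j(x)}}f(z).
\]
This is the mean of $f$ at a token that agrees with $x$ at level $j$. In particular, $A_0f=(f)_{V_k}$ and $A_kf=f$.

\subsection{One round of the coupling}

\begin{lemma}\label{lem:round}
Let $0\le j<k$. Let $\gamma'\subset V_k$ be a connected set such that $\varphi_j(\gamma')$ meets both faces $\{y_1=0\}$ and $\{y_1=\ell^j-1\}$ of $V_j$. Then, for every $x\in\gamma'$,
\[
|A_{j+1}f(x)-A_jf(x)|\le N\,\#\Gamma\sum_{y\in\gamma'}g_j(y).
\]
\end{lemma}

\begin{proof}
Let $Q\subset V_k$ be a $(j+1)$-cell. It contains exactly $N$ points $z$ with $\varphi_j(z)=\varphi_j(x)$. It contains exactly one point $z_Q$ with $\varphi_{j+1}(z_Q)=\varphi_{j+1}(x)$, and by \eqref{eq:fold} this is one of those $N$ points. Coupling each of them with $z_Q$, we obtain
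\begin{equation}\label{eq:coupling}
A_jf(x)-A_{j+1}f(x)=\frac1{N^{k-j}}\sum_Q\ \sum_{\substack{z\in Q\\ \varphi_j(z)=\varphi_j(x)}}G(z,z_Q).
\end{equation}

Put $S:=\bigcup_{\tau\in\Gamma}\tau\varphi_j(\gamma')$. The set $\varphi_j(\gamma')$ is connected, so Lemma \ref{lem:orbit} shows that $Q\cap\varphi_j^{-1}(S)$ is connected. This set contains all the points of $Q$ that occur in \eqref{eq:coupling}. By \eqref{eq:cost},
\begin{align*}
|A_jf(x)-A_{j+1}f(x)|
&\le\frac N{N^{k-j}}\sum_{\substack{z\in V_k\\ \varphi_j(z)\in S}}g(z)\\
&\le\frac N{N^{k-j}}\sum_{y\in\gamma'}\ \sum_{\tau\in\Gamma}\ \sum_{\substack{z\in V_k\\ \varphi_j(z)=\tau\varphi_j(y)}}g(z)
=N\,\#\Gamma\sum_{y\in\gamma'}g_j(y).\qedhere
\end{align*}
\end{proof}

\subsection{Choice of the route}
Let $\gamma$ be a crossing. For $t\in\{0,\dots,\ell^k-1\}$, let $x^t$ be the first point of $\gamma$ whose first coordinate equals $t$. The first coordinate starts from $0$ and changes by at most one in each step. Hence the points $x^0,x^1,\dots$ appear on $\gamma$ in this order.

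Fix $0\le j<k$. For $0\le m<\ell^{k-j}$, let $\gamma_{j,m}$ be the part of $\gamma$ from $x^{m\ell^j}$ to $x^{(m+1)\ell^j-1}$. These subpaths are pairwise disjoint. The two ends of $\gamma_{j,m}$ are folded by $\varphi_j$ onto the two faces in Lemma \ref{lem:round}. Moreover, $\gamma_{j,m}$ contains $x^t$ for the $\ell^j$ values $m\ell^j\le t<(m+1)\ell^j$. Therefore
\begin{align*}
\frac1{\ell^k}\sum_{t}|A_{j+1}f(x^t)-A_jf(x^t)|
&\le N\,\#\Gamma\,\ell^{j-k}\sum_m\sum_{y\in\gamma_{j,m}}g_j(y)\\
&\le N\,\#\Gamma\,\ell^{j-k}\sum_{y\in\gamma}g_j(y).
\end{align*}
Summing over $j$ gives
\[
\frac1{\ell^k}\sum_t\big|f(x^t)-(f)_{V_k}\big|\le\sum_{y\in\gamma}\big(\rho(y)-g(y)\big).
\]
Finally, $|f(x)-f(x^t)|\le\sum_{y\in\gamma}g(y)$ for all $x\in\gamma$ and all $t$, by \eqref{eq:cost}. This proves Lemma \ref{lem:key}. \qed

\section{Proof of Theorem \ref{thm:poincare}}\label{sec:poincare}

The key lemma gives the comparison between averages and conductance that the scheme of \cite{KZ,Ki} requires. The rest of this section follows that scheme. Multiplicativity statements like Lemma \ref{lem:scaling} also appear in \cite{BK,Sh}.

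\subsection{Averages on adjacent cells}

\begin{lemma}\label{lem:adjacent}
Let $j\ge0$ and let $F$ be a face of $V_j$. Every map $h$ from $V_j$ to a Banach space satisfies
\begin{equation}\label{eq:face}
\cC_j\,|(h)_{V_j}|^p\lesssim E(h;V_j)+\sum_{y\in F}|h(y)|^p .
\end{equation}
If $Q$ and $Q'$ are adjacent $j$-cells, then every map $f$ from $Q\cup Q'$ to a Banach space satisfies
\begin{equation}\label{eq:adjacent}
\cC_j\,|(f)_Q-(f)_{Q'}|^p\lesssim E(f;Q\cup Q').
\end{equation}
\end{lemma}

\begin{proof}
The case $j=0$ is trivial. Let $j\ge1$. By symmetry we may take $F=\{y_1=0\}$. Let $\rho$ be the comparison function of $h$. Applying Lemma \ref{lem:key} at the first point of a crossing $\gamma$, we get
\[
|(h)_{V_j}|\le\sum_{y\in\gamma}\big(\rho+|h|\mathbf 1_F\big)(y).
\]
Now \eqref{eq:face} follows from Lemma \ref{lem:dual} and \eqref{eq:rho}.

For \eqref{eq:adjacent}, let $Q=Q_j(a)$ and $Q'=Q_j(a+e_m)$. Consider the difference of $f$ at mirror points,
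\[
h(y):=f(\ell^ja+y)-f\big(\ell^j(a+e_m)+R_my\big).
\]
On the face $\{y_m=\ell^j-1\}$, the values of $h$ are increments of $f$ along distinct edges between $Q$ and $Q'$. Since $(h)_{V_j}=(f)_Q-(f)_{Q'}$, the claim follows from \eqref{eq:face}.
\end{proof}

\subsection{Cutoff functions}
We call $\psi:V\to[0,1]$ a \emph{cutoff} for $Q=Q_j(a)$ if
\[
\psi=1\text{ on }Q,\qquad\psi=0\text{ on }Q_j(b)\text{ for }|b-a|\ge2,\qquad E(\psi;V)\le d\,3^d\,\cC_j .
\]
Every edge on which $\psi$ does not vanish identically is contained in
\[
Q^*:=B(\ell^ja,2\ell^j).
\]

Each cell has a \emph{standard cutoff}. For $j=0$ it is the indicator function of $Q$. For $j\ge1$, let $h:V_j\to[0,1]$ be a minimizer in \eqref{eq:cap}. By convexity we may average it so that it is invariant under $R_2,\dots,R_d$. For $b\in V$ and $y\in V_j$, define
\[
H_m(\ell^jb+y):=\begin{cases}
h(T_my)&\text{if }b_m=a_m-1,\\
1&\text{if }b_m=a_m,\\
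h(T_mR_my)&\text{if }b_m=a_m+1,\\
0&\text{otherwise.}
\end{cases}
\]
The function $H_m$ takes the same value at both ends of any edge between different $j$-cells, and its energy in each cell is at most $\cC_j$. Hence $\psi:=\min_mH_m$ is a cutoff. For every $j\ge0$, the standard cutoff satisfies in addition
\begin{equation}\label{eq:vanish}
\psi(x)=0\qquad\text{if }x_1\le\ell^j(a_1-1)\ \text{ or }\ x_1\ge\ell^j(a_1+2)-1 .
\end{equation}

\begin{lemma}\label{lem:glue}
Let $\cW$ be a finite family of cells covering a set $T\subset V$, and suppose that no point lies in more than $M$ of the sets $Q^*$, $Q\in\cW$. For $Q\in\cW$, let $j(Q)$ be its level, $\psi_Q$ a cutoff for it and $c_Q$ a real number. Put
\[
h:=\frac{\sum_Qc_Q\psi_Q}{\sum_Q\psi_Q}\ \text{ on }T,\qquad
\omega_Q:=\max\big\{|c_Q-c_{Q'}|:Q'\in\cW,\ Q^*\cap Q'^*\ne\emptyset\big\}.
\]
Then $E(h;T)\le C\sum_Q\cC_{j(Q)}\,\omega_Q^p$, where $C=C(d,p,M)$.
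\end{lemma}

\begin{proof}
Fix an edge $xy$ in $T$. Only the cells with $x\in Q^*$ contribute to $h(x)$ and $h(y)$, and there are at most $M$ of them. In this proof, all cells are taken among these. Put $\theta_Q:=\psi_Q/\sum_{Q'}\psi_{Q'}$. Since $\sum_{Q'}\psi_{Q'}\ge1$ on $T$,
\[
|\theta_Q(x)-\theta_Q(y)|\le2\sum_{Q'}|\psi_{Q'}(x)-\psi_{Q'}(y)| .
\]
For a fixed cell $Q_0$ we have $h(x)-h(y)=\sum_Q(c_Q-c_{Q_0})(\theta_Q(x)-\theta_Q(y))$, and $|c_Q-c_{Q_0}|\le2\omega_{Q'}$ for every $Q'$. Thus
\[
|h(x)-h(y)|\le4M\sum_{Q'}\omega_{Q'}|\psi_{Q'}(x)-\psi_{Q'}(y)| .
\]
Raise this to the power $p$ and sum over the edges.
\end{proof}

As a special case, let $F:V_k\to\R$, let $\cW$ consist of the $j$-cells of $T=V_{k+j}$, and let $c_{Q_j(a)}=F(a)$. We denote the resulting function $h$ by $I_jF$. If $Q_j(a)^*$ meets $Q_j(b)^*$, then $|a-b|\le4$. By \eqref{eq:ball}, $a$ and $b$ are then joined in $V$ by a path of bounded length, and $\varphi_k$ folds this path into $V_k$. Hence
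\begin{equation}\label{eq:interp}
E(I_jF;V_{k+j})\lesssim\cC_j\,E(F;V_k).
\end{equation}

\subsection{The exponent $\beta$}

\begin{lemma}\label{lem:scaling}
There is $\beta\ge p$ such that
\begin{equation}\label{eq:scaling}
\cC_k\asymp\ell^{k(d_f-\beta)}\qquad\text{for all }k\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $j,k\ge1$. If $F$ is a minimizer for $\cC_k$ and we use the standard cutoffs, then $I_jF$ is admissible for $\cC_{k+j}$, by \eqref{eq:vanish}. So \eqref{eq:interp} gives $\cC_{k+j}\lesssim\cC_j\cC_k$.

Conversely, let $f$ be a minimizer for $\cC_{k+j}$, and put $F(a):=(f)_{Q_j(a)}$ for $a\in V_k$. The function
\[
\sigma:=|\nabla F|+|F|\,\mathbf 1_{\{a_1=0\}}+|1-F|\,\mathbf 1_{\{a_1=\ell^k-1\}}
\]
has sum at least $1$ along every crossing of $V_k$. Lemma \ref{lem:adjacent} gives $\cC_j\|\sigma\|_p^p\lesssim\cC_{k+j}$. By Lemma \ref{lem:dual}, $\cC_j\cC_k\lesssim\cC_{k+j}$.

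Thus, for some $C$, the sequence $C\cC_k$ is submultiplicative and the sequence $\cC_k/C$ is supermultiplicative. Fekete's lemma gives $\kappa>0$ with $\cC_k\asymp\kappa^k$, and we define $\beta$ by $\kappa=\ell^{d_f-\beta}$. The test function $x_1/(\ell^k-1)$ shows that $\cC_k\lesssim N^k\ell^{-kp}$. Hence $\beta\ge p$.
\end{proof}

\subsection{Conclusion}
Let $M_jf$ be the function that equals $(f)_Q$ on each $j$-cell $Q$. By (C2), the $N$ subcells of a $(j+1)$-cell $P$ are connected through adjacency. So \eqref{eq:adjacent} and \eqref{eq:scaling} give
\[
\sum_P|M_jf-M_{j+1}f|^p\lesssim N^j\cC_j^{-1}E(f;P)\lesssim\ell^{j\beta}E(f;P).
\]
Sum this over the cells $P$ contained in a $k$-cell $Q$, and apply Minkowski's inequality to $f-(f)_Q=\sum_{j<k}(M_jf-M_{j+1}f)$. We obtain
\begin{equation}\label{eq:cellPI}
\sum_Q|f-(f)_Q|^p\lesssim\ell^{k\beta}E(f;Q).
\end{equation}
Part (a) follows by applying \eqref{eq:cellPI} and \eqref{eq:adjacent} to the at most $2^d$ cells in \eqref{eq:ball}.

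For part (b), take $\eta=\mathbf 1_{B(x,r)}$ if $r<2$. Otherwise choose $j$ with $\ell^j\le r/2<\ell^{j+1}$. Let $\eta$ be the maximum of the standard cutoffs of the $j$-cells that meet $B(x,r)$. There are boundedly many such cells, so $E(\eta;V)\lesssim\cC_j\lesssim r^{d_f-\beta}$. \qed

\section{Proof of Theorem \ref{thm:harnack}}\label{sec:harnack}

From now on $p>1$. We call $v$ a \emph{subsolution} in a set if $\Delta_pv\ge0$ there, and a \emph{supersolution} if $\Delta_pv\le0$ there. If $v$ is a subsolution, then so is $(v-\lambda)_+$ for any $\lambda\in\R$.

\subsection{Caccioppoli inequality}
The energy of a cutoff need not be spread evenly, so we cannot simply multiply a subsolution by a cutoff. We use instead the Whitney type competitor of Eriksson-Bique \cite{EB}.

\begin{lemma}\label{lem:cacc}
Let $f\ge0$ be a subsolution in $B(x_0,R)$, and let $0\le t<R$. Then
\[
E\big(f;B(x_0,t)\big)\lesssim(R-t)^{-\beta}\sum_{B(x_0,R)}f^p .
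\]
\end{lemma}

\begin{proof}
Write $B_t:=B(x_0,t)$, $e(t):=E(f;B_t)$ and $J:=\sum_{B_R}f^p$. It is enough to prove
\begin{equation}\label{eq:hole}
e(t)\le C\big(e(t')-e(t)\big)+C(t'-t)^{-\beta}J\qquad\text{for }0\le t<t'\le R .
\end{equation}
Indeed, \eqref{eq:hole} gives $e(t)\le\vartheta e(t')+(t'-t)^{-\beta}J$ with $\vartheta=C/(C+1)$. We then iterate along the radii $R-(R-t)q^i$, where $q\in(0,1)$ satisfies $\vartheta q^{-\beta}<1$.

Put $s:=t'-t$ and $L:=40\ell^2$. If $s<3L\ell^2$, then \eqref{eq:hole} follows from $e(t)\lesssim J$. Otherwise, let $m\ge1$ be the largest integer with $3L\ell^{m+1}\le s$. Put
\[
\delta(y):=t'-|y-x_0|,\qquad T:=\{y\in V:L\le\delta(y)\le L\ell^{m+1}\}.
\]
Let $\cW$ consist of the $j$-cells, $0\le j\le m$, that meet $\{L\ell^j\le\delta\le L\ell^{j+1}\}$. They cover $T$. For $Q=Q_j(a)\in\cW$, set $Q^{**}:=B(\ell^ja,16\ell^{j+2})$. Then
\begin{equation}\label{eq:whitney}
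\begin{split}
Q^*&\subset\{(L-3)\ell^j\le\delta\le(L\ell+3)\ell^j\},\\
Q^{**}&\subset\{\tfrac12L\ell^j\le\delta\le2L\ell^{j+1}\}.
\end{split}
\end{equation}
Hence the sets $Q^{**}$ have bounded overlap and lie in $B_{t'}\setminus B_t$. If $Q^*$ meets $Q'^*$, then the levels of $Q$ and $Q'$ differ by at most one, and $Q\cup Q'\subset B(\ell^ja,4\ell^{j+1})$. In that case Theorem \ref{thm:poincare}(a) gives
\begin{equation}\label{eq:close}
\cC_j\,|(f)_Q-(f)_{Q'}|^p\lesssim E(f;Q^{**}).
\end{equation}

Define $h$ on $T$ as in Lemma \ref{lem:glue}, using the standard cutoffs. Take $c_Q:=(f)_Q$ if $j(Q)<m$, and $c_Q:=0$ if $j(Q)=m$. By \eqref{eq:close} and Jensen's inequality,
\[
\cC_{j(Q)}\,\omega_Q^p\lesssim E(f;Q^{**})+\ell^{-m\beta}\sum_{Q^{**}}f^p .
\]
The last term accounts for pairs of cells with levels $m-1$ and $m$. Since $\ell^m\asymp s$, Lemma \ref{lem:glue} yields
\begin{equation}\label{eq:Eh}
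E(h;T)\lesssim e(t')-e(t)+s^{-\beta}J .
\end{equation}
By \eqref{eq:whitney}, $h=f$ on $T\cap\{\delta<L+1\}$ and $h=0$ on $T\cap\{\delta>L\ell^{m+1}-1\}$. Extend $h$ by $f$ on $\{\delta<L\}$ and by $0$ on $\{\delta>L\ell^{m+1}\}$. On an edge not contained in $T$, either $h=f$ at both ends or $h=0$ at both ends.

The function $\tilde h:=\min\{h,f\}$ vanishes on $B_t$, equals $f$ on $\{\delta<L\}$, and is at most $f$. Convexity gives
\[
\sum w_{xy}\big(|\tilde h(x)-\tilde h(y)|^p-|f(x)-f(y)|^p\big)\ge p\sum_{x\in V}(f-\tilde h)(x)\,\Delta_pf(x)\ge0,
\]
where the first sum is over the edges in $B_{t'}$. Each increment of $\tilde h$ is bounded by the larger of the corresponding increments of $h$ and $f$. Therefore
\[
e(t)\le e(t')\le\Lambda^2\big(e(t')-e(t)+E(h;T)\big),
\]
and \eqref{eq:hole} follows from \eqref{eq:Eh}.
\end{proof}

\subsection{De Giorgi's iteration and Moser's logarithmic estimate}

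\begin{lemma}\label{lem:DG}
For every $\delta\in(0,1)$ there is $\nu\in(0,1)$, depending only on $\delta$, $d$, $\ell$, $p$ and $\Lambda$, with the following property. Let $r>0$ and let $v$ be a subsolution in $B(x,r)$ with $v\le1$ there. If $v>0$ at no more than $\nu\,\#B(x,r)$ points of $B(x,r)$, then $v(x)\le\delta$.
\end{lemma}

\begin{proof}
The case $r<1$ is trivial. Let $r\ge1$ and suppose that $v(x)>\delta$. Put
\begin{gather*}
r_i:=4^{-i}r,\qquad\lambda_i:=\delta(1-2^{-i}),\\
n_i:=\#\{y\in B(x,r_i):v(y)>\lambda_i\},\qquad a_i:=n_ir_i^{-d_f}.
\end{gather*}
Then $a_0\lesssim\nu$. Also $n_i\ge1$ for all $i$, so $a_i\to\infty$.

Assume that $a_i\le4^{-d_f}/(2N)$, and let $j$ be minimal with $N^j\ge2n_i$. Then $\ell^j\le(2Na_i)^{1/d_f}r_i\le r_i/4$. So every $j$-cell $Q$ that meets $B(x,r_{i+1})$ lies in $B(x,r_i/2)$. The function $f:=(v-\lambda_i)_+$ vanishes on at least half of $Q$, and hence \eqref{eq:cellPI} gives $\sum_Qf^p\lesssim\ell^{j\beta}E(f;Q)$. Summing over these cells and using Lemma \ref{lem:cacc}, we get
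\[
(2^{-i-1}\delta)^pn_{i+1}\lesssim\ell^{j\beta}E\big(f;B(x,r_i/2)\big)\lesssim\ell^{j\beta}r_i^{-\beta}n_i\lesssim a_i^{\varepsilon}n_i,
\]
where $\varepsilon:=\beta/d_f$. Thus $a_{i+1}\le C\delta^{-p}2^{ip}a_i^{1+\varepsilon}$. If $\nu$ is small enough, induction gives $a_i\le2^{-ip/\varepsilon}a_0$ for all $i$. This contradicts $a_i\to\infty$.
\end{proof}

For a positive function $u$, write $m(x,r):=(\log u)_{B(x,r)}$.

\begin{lemma}\label{lem:log}
Let $r>0$ and let $u$ be a positive supersolution in $B(x,12\ell r)$. Then
\begin{equation}\label{eq:bmo}
\big(|\log u-m(x,r)|\big)_{B(x,r)}\lesssim1
\end{equation}
and
\begin{equation}\label{eq:lower}
u(x)\gtrsim e^{m(x,r)} .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $r\ge1$. Let $\eta$ be the function given by Theorem \ref{thm:poincare}(b) for the ball $B(x,4\ell r)$. Multiply the inequality $-\Delta_pu\ge0$ by $\eta^pu^{1-p}$ and sum by parts. Orient each edge $yz$ that meets the support of $\eta$ so that $t:=u(y)/u(z)\ge1$. We obtain
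\[
\sum w_{yz}\Big[(1-1/t)^{p-1}\eta(y)^p-(t-1)^{p-1}\eta(z)^p\Big]\ge0 .
\]
For $t>1$, convexity gives
\[
\eta(y)^p\le t^{p-1}\eta(z)^p+(1-1/t)^{1-p}|\eta(y)-\eta(z)|^p .
\]
So each bracket is at most $|\eta(y)-\eta(z)|^p$. On the edges of $B(x,4\ell r)$, the bracket equals $-(t-1)^{p-1}(1-t^{1-p})$, which is at most $-c(\log t)^p$ with $c=c(p)>0$. Hence
\[
E\big(\log u;B(x,4\ell r)\big)\lesssim E(\eta;V)\lesssim r^{d_f-\beta},
\]
and \eqref{eq:bmo} follows from Theorem \ref{thm:poincare}(a).

For $\lambda>0$, the function $v:=1-e^{\lambda-m(x,r)}u$ is a subsolution with $v\le1$ in $B(x,r)$. By \eqref{eq:bmo}, it is positive on a fraction at most $C/\lambda$ of this ball. For a large fixed $\lambda$, Lemma \ref{lem:DG} gives $v(x)\le\frac12$. This is \eqref{eq:lower}.
\end{proof}

\subsection{Conclusion}
We use a weighted maximum, in the manner of DiBenedetto and Trudinger \cite{DT}. Let $u$ be nonnegative and $p$-harmonic in $B(x_0,36\ell R)$. By adding a small constant and rescaling, we may assume that $u>0$ there and that $m(x_0,3R)=0$. Applying \eqref{eq:bmo} along a chain of balls whose radii double, we find $\tau\lesssim1$, $\tau\ge1$, such that
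\begin{equation}\label{eq:chain}
|m(x,r)|\le\tau\big(1+\log(R/r)\big)\qquad\text{for }x\in B(x_0,2R),\ 0<r\le R .
\end{equation}
With $r=R$, \eqref{eq:lower} and \eqref{eq:chain} give $u\gtrsim1$ on $B(x_0,R)$.

Let $x$ maximize $u(y)(2R-|y-x_0|)^\tau$ over $y\in B(x_0,2R)$, and put $r:=(2R-|x-x_0|)/2$. Then $0<r\le R$, and $u\le2^\tau u(x)$ on $B(x,r)$. Apply Lemma \ref{lem:DG} with
\[
v:=\frac{u-u(x)/2}{2^\tau u(x)},\qquad\delta:=2^{-\tau-2}<v(x).
\]
It shows that $u>u(x)/2$ on a fraction at least $\nu$ of $B(x,r)$. By \eqref{eq:bmo},
\[
\log\big(u(x)/2\big)\le m(x,r)+C/\nu .
\]
Now \eqref{eq:chain} gives $u(x)r^\tau\lesssim R^\tau$. By the choice of $x$, we have $u\lesssim1$ on $B(x_0,R)$. This proves the Harnack inequality.

If $u$ is $p$-harmonic in $B(x,36\ell r)$ with $r\ge1$, we apply the Harnack inequality to $u-\min u$ and $\max u-u$, the extrema being taken over this ball. This gives
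\begin{equation}\label{eq:decay}
\osc_{B(x,r)}u\le\frac{C-1}{C+1}\osc_{B(x,36\ell r)}u .
\end{equation}
The H\"older estimate follows by iteration. \qed

\section{A formulation on the compact carpet}\label{sec:limit}

Let $K\subset[0,1]^d$ be the nonempty compact set with $K=\ell^{-1}(D+K)$, and let $\mu$ be the self-similar probability measure on $K$ with equal weights. For $f\in L^p(\mu)$ and $a\in V_k$, put
\[
f_k(a):=\int_Kf\big(\ell^{-k}(a+x)\big)\,d\mu(x),\qquad\cE_k(f):=\cC_k^{-1}E(f_k;V_k).
\]
Following \cite{KZ,Ki,MS}, we define the Sobolev space $W^p$ as the set of $f\in L^p(\mu)$ for which the norm $(\|f\|_{L^p(\mu)}^p+\sup_k\cE_k(f))^{1/p}$ is finite.

\begin{theorem}\label{thm:limit}
Let $1<p<\infty$. Then $\sup_k\cE_k(f)\lesssim\liminf_k\cE_k(f)$ for every $f\in L^p(\mu)$, and $W^p$ is a reflexive Banach space. The H\"older continuous functions in $W^p$ are dense in both $W^p$ and $C(K)$.
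\end{theorem}

We first construct H\"older continuous cutoffs. In this section all the weights $w_{xy}$ equal $1$.

\begin{lemma}\label{lem:holder}
There is $\alpha'=\alpha'(d,\ell,p)\in(0,1)$ such that every $j$-cell has a cutoff $\psi$ with $|\psi(x)-\psi(z)|\lesssim(|x-z|/\ell^j)^{\alpha'}$ for all $x,z\in V$.
\end{lemma}

\begin{proof}
Let $Q=Q_j(a)$, and let $Z$ be the union of the cells $Q_j(b)$ with $|b-a|\ge2$. Let $\psi$ minimize $E(\cdot\,;V)$ among the functions equal to $1$ on $Q$ and to $0$ on $Z$. Then $\psi$ is a cutoff. It is a subsolution outside $Q$ and a supersolution outside $Z$. Put $A:=925\ell^2$. It is enough to find $c=c(d,\ell,p)>0$ such that
\[
\osc_{B(x,r)}\psi\le(1-c)\osc_{B(x,Ar)}\psi\qquad\text{whenever }1\le r\le\ell^j/(2A).
\]
For such $r$, the ball $B(x,Ar)$ cannot meet both $Q$ and $Z$. If $B(x,36\ell r)$ meets neither of them, we use \eqref{eq:decay}.

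Suppose that $B(x,36\ell r)$ meets $Z$, and put $r':=37\ell r$. Since $Z$ is a union of $j$-cells, it contains a fixed positive fraction of $B(x,r')$. Let $M$ be the maximum of $\psi$ on $B(x,Ar)$, which is also its oscillation there. We may assume $M>0$. For $\varepsilon>0$, the function $u:=1-\psi/M+\varepsilon$ is a positive supersolution in $B(x,Ar)=B(x,25\ell r')$, and $u\ge1$ on $Z$. For $y\in B(x,r)$, \eqref{eq:bmo} gives $m(y,2r')\ge-C$, and then \eqref{eq:lower} gives $u(y)\ge c$. Letting $\varepsilon\to0$, we get $0\le\psi\le(1-c)M$ on $B(x,r)$. If $B(x,36\ell r)$ meets $Q$, the same argument applies to $1-\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
For $h:V_{n+i}\to\R$, let $\bar h(a):=(h)_{Q_i(a)}$, $a\in V_n$. By \eqref{eq:adjacent} and \eqref{eq:scaling},
\begin{equation}\label{eq:monotone}
\cC_n^{-1}E(\bar h;V_n)\lesssim\cC_{n+i}^{-1}E(h;V_{n+i}).
\end{equation}
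For $h=f_{n+i}$ we have $\bar h=f_n$, and the first assertion follows. The space $W^p$ is complete because $\sup_k\cE_k$ is lower semicontinuous on $L^p(\mu)$. Replacing $\sup_k\cE_k$ by the limit of $\cE_k$ along a free ultrafilter gives an equivalent norm. This norm satisfies Clarkson's inequalities, so $W^p$ is reflexive.

Fix $k$, and define the operators $I_j$ with the cutoffs of Lemma \ref{lem:holder}. Regard $I_jF$ as a function on $\ell^{-k-j}V_{k+j}\subset K$. For each $F:V_k\to\R$, these functions are H\"older continuous uniformly in $j$. By the Arzel\`a--Ascoli theorem they converge uniformly, along a subsequence, to a H\"older continuous function on $K$. Since $I_j$ is linear and $V_k$ is finite, one subsequence works for all $F$. Let $P_kf$ be the limit for $F=f_k$. Applying \eqref{eq:monotone} and \eqref{eq:interp} to $I_jf_k$ and letting $j\to\infty$, we get
\begin{equation}\label{eq:Pk}
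\sup_n\cE_n(P_kf)\lesssim\cE_k(f).
\end{equation}
In particular, $P_kf\in W^p$.

On $\ell^{-k}(a+K)$, each value of $P_kf$ is a convex combination of the numbers $f_k(b)$ with $|b-a|\le1$. Hence $P_kf\to f$ uniformly if $f\in C(K)$, which proves density in $C(K)$. For the same reason, the linear operators $P_k$ are uniformly bounded on $L^p(\mu)$. Thus $P_kf\to f$ in $L^p(\mu)$ for every $f\in L^p(\mu)$. If $f\in W^p$, then \eqref{eq:Pk} and reflexivity show that $P_kf\to f$ weakly in $W^p$. By Mazur's lemma, convex combinations of the functions $P_kf$ converge to $f$ in norm.
\end{proof}

\appendix
\section{Symmetries of the cube}

\begin{lemma}\label{lem:orbit}
Let $j\ge0$, and let $\sigma\subset V_j$ be a connected set that meets both faces $\{y_1=0\}$ and $\{y_1=\ell^j-1\}$. Put $S:=\bigcup_{\tau\in\Gamma}\tau\sigma$. Then $Q\cap\varphi_j^{-1}(S)$ is connected for every $(j+1)$-cell $Q$.
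\end{lemma}

\begin{proof}
Take a path in $\sigma$ from the first face to the second. Along it, the integer $y_1-y_m$ starts nonpositive, ends nonnegative, and changes by at most one in each step. So the path contains a fixed point of $T_m$. The path also contains either a fixed point of $R_1$ or an edge $\{y,R_1y\}$. Hence $\sigma\cap\tau\sigma\ne\emptyset$ for each $\tau\in\{R_1,T_2,\dots,T_d\}$. These elements generate $\Gamma$, so $S$ is connected.

Since $S$ is invariant under $\Gamma$, it meets every face, and $Q_j(a)\cap\varphi_j^{-1}(S)=\ell^ja+S$ for all $a\in V$. Suppose that $a$ and $a+e_m$ belong to $V$, and choose $y\in S$ with $y_m=\ell^j-1$. Then
\[
\ell^ja+y\sim\ell^j(a+e_m)+R_my .
\]
So the copies of $S$ in adjacent cells are joined by an edge. The indices of the $j$-cells in $Q$ form a translate of $D$, which is connected by (C2).
\end{proof}

\begin{lemma}\label{lem:connected}
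Each $V_k$ is connected. The intersection of $V$ with any small box is empty or connected.
\end{lemma}

\begin{proof}
The first claim follows by induction from Lemma \ref{lem:orbit} with $\sigma=V_j$. This set meets all faces by (C1) and (C2).

It is enough to prove the second claim for each $V_k$. We argue by induction, using $V_k=\ell V_{k-1}+D$. Let $\Pi=\prod_m\Pi_m$ be a small box, and write its points as $\ell b+y$ with $y\in\{0,\dots,\ell-1\}^d$. For each $m$, either $b_m$ is constant on $\Pi$, or $\Pi_m=\{\ell i-1,\ell i\}$ for some integer $i$. In the second case, moving in direction $m$ changes $b_m$ by one and replaces $y$ by $R_my$. By (C1), this does not affect whether $y\in D$. Hence $V_k\cap\Pi$ is isomorphic to the Cartesian product of graphs $V_{k-1}\cap\Pi'$ and $D\cap\Pi''$, where $\Pi'$ and $\Pi''$ are small boxes. Each factor is empty or connected, and so is the product.
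\end{proof}

\end{document}
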